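\documentclass[11pt]{article}

\usepackage{amsmath, amssymb, amsthm}
\usepackage[british]{babel}
\numberwithin{equation}{section}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Failure of the linear Coulomb gap law\\ in a planar array with random offset charges}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Efros--Shklovskii law predicts that, in the ground state of a disordered
two-dimensional system of localised electrons with $1/r$ repulsion, the
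single-particle density of states vanishes linearly at the Fermi level. We disprove
this law for the square array of grains with independent uniform offset charges. For
every sufficiently large charging energy, the density of states in the thermodynamic
limit is $O(|E|^{1+\gamma})$ for some $\gamma>0$. The proof has two parts. First, the
Efros--Shklovskii bound holds, up to an arbitrarily small power, for the larger class
of excitations in which the added electron is dressed by a cloud of dipoles. Second,
dressed excitations outnumber bare ones by a fixed power of the energy. The tools are
coarse-graining, log-concavity and a maximum principle for degenerate ground states.
\end{abstract}


\section{Introduction and main result}
\label{intro}

When localised electrons repel each other through an unscreened Coulomb potential,
stability of the ground state depletes the sites at which an electron can be added or
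removed at small cost. Efros and Shklovskii~\cite{ES75} and Efros~\cite{E76} argued
that in two dimensions the resulting \emph{Coulomb gap} has the universal shape
\begin{equation}
\label{ESlaw}
g(E)\sim \tfrac{2}{\pi}\,|E|, \qquad E\to0,
\end{equation}
where $g$ is the single-particle density of states and the pair potential is $1/r$.
The argument uses stability against the hop of one electron. A ground state is also
stable against the simultaneous motion of many electrons, and it has long been debated
whether these further constraints change the exponent in \eqref{ESlaw}.

We show that they do, for the random offset charge model of a granular film with a
large charging energy.

Section~\ref{setting} introduces the model, Section~\ref{result} contains the main
theorem, and Section~\ref{disc} places it in context. Section~\ref{proof} describes the
set of stable potentials and reduces the theorem to three propositions, which are
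proved in Section~\ref{props}. Appendix~\ref{app} collects the electrostatic estimates.


\subsection{Random offset charges}
\label{setting}

Let $\Lambda=\{1,\dots,\ell\}^2$. Write $\ip{\cdot}{\cdot}$ for the standard inner
product on $\R^\Lambda$ and $(e_x)_{x\in\Lambda}$ for the standard basis. Given a
\emph{charging energy} $U>2$, put
\begin{equation}
V=U\,\mathrm{Id}+G, \qquad G_{xx}=0, \qquad G_{xy}=|x-y|^{-1}\quad (x\neq y).
\end{equation}
The matrix $V$ is positive definite (Lemma~\ref{lem:pos}). Let $Q=(Q_x)_{x\in\Lambda}$
be i.i.d.\ \emph{offset charges}, uniform on $[0,1]$. The energy of a configuration
$n\in\Z^\Lambda$ of excess electrons is
\begin{equation}
\label{ham}
H_Q(n)=\tfrac12\ip{n-Q}{V(n-Q)}.
\end{equation}
Almost surely $H_Q$ has a unique minimiser $n^*$, the \emph{ground state}. Its
\emph{potential} $u=V(n^*-Q)$ depends on $Q$ only modulo $\Z^\Lambda$. An
\emph{excitation} $q\in\Z^\Lambda$ costs the energy $H_Q(n^*+q)-H_Q(n^*)=\omega_u(q)$,
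where
\begin{equation}
\omega_u(q)=\ip{u}{q}+\tfrac12\ip{q}{Vq}.
\end{equation}
For all $u$, $q$ and $q'$ we have
\begin{equation}
\label{add}
\omega_u(q+q')=\omega_u(q)+\omega_u(q')+\ip{q}{Vq'}.
\end{equation}
The set of stable potentials,
\begin{equation}
K=\big\{u\in\R^\Lambda\colon\,\omega_u(q)\geq0 \text{ for all } q\in\Z^\Lambda\big\},
\end{equation}
is a symmetric convex body. Taking $q=\pm e_x$ shows that
$K\subset[-U/2,U/2]^\Lambda$. The set $V^{-1}K$ is the Voronoi cell of $\Z^\Lambda$ for
the quadratic form $V$, and hence a fundamental domain up to a null set. Therefore
\begin{equation}
\label{unif}
u \text{ is uniformly distributed on } K.
\end{equation}


\subsection{The density of states}
\label{result}

Adding an electron at $x$, with all other charges held fixed, costs
\begin{equation}
E_x=\omega_u(e_x)=\tfrac12U+u_x .
\end{equation}
Removing one costs $\frac12U-u_x$, which has the same law. Pr\'ekopa's
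theorem~\cite{P73} states that marginals of log-concave functions are log-concave. By
\eqref{unif}, the density $g_x$ of $E_x$ is therefore log-concave and symmetric about
$U/2$, and so it is non-decreasing on $(0,U/2]$. Define the \emph{density of states}
and its integrated version by
\begin{equation}
g(E)=\limsup_{\ell\to\infty}\frac1{\ell^2}\sum_{x\in\Lambda}g_x(|E|),
\qquad
\nu(\eps)=\limsup_{\ell\to\infty}\frac1{\ell^2}\sum_{x\in\Lambda}\Pr(E_x\leq\eps).
\end{equation}

\begin{theorem}
\label{thm:main}
{\rm {\bf [The gap is deeper than linear]}}\\
There is a $U_0<\infty$ with the following property. For every $U\geq U_0$ there are
$\gamma>0$ and $C<\infty$ such that
\begin{equation}
\nu(\eps)\leq C\eps^{2+\gamma}\quad(\eps>0),
\qquad
g(E)\leq C|E|^{1+\gamma}\quad(0<|E|\leq1).
\end{equation}
In particular, \eqref{ESlaw} fails, also when $2/\pi$ is replaced by any other positive
constant.
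\end{theorem}


\subsection{Discussion}
\label{disc}

{\bf 0.}
The following heuristic is not part of the proof. Call the hop of an electron to a
neighbouring site a \emph{dipole}. An electron added at distance $r$ changes the cost
of a dipole by order $r^{-2}$. If dipole costs have a positive density at zero, then
each annulus $\{r\leq|x|<2r\}$ has a chance of order one to contain a dipole that flips
when the electron arrives. The event $E_x\leq\eps$ forbids this in all annuli with
$r\ll\eps^{-1/2}$, which should cost a power of $\eps$. On the other hand, the count of
Efros and Shklovskii sees only the total charge of an excitation, and so should apply
whether or not dipoles flip. Two obstacles stand in the way of a proof. The dipoles
must be controlled \emph{conditionally} on an event of probability less than $\eps^2$.
Moreover, the potential of a dipole is not summable in the plane, so that flipping it
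might set off a rearrangement arbitrarily far away.

\medskip\noindent
{\bf 1.}
The polarisation mechanism is due to Efros~\cite{E76} and to Baranovskii, Shklovskii
and Efros~\cite{BSE80}, who used it to predict an exponentially small density of states
in three dimensions; see also Efros, Skinner and Shklovskii~\cite{ESS11}. In that case
the number of dipoles that respond grows like a power of $1/\eps$. The planar case is
marginal, and \eqref{ESlaw} remains the standard description, for instance of
tunnelling into thin films~\cite{BDA00}. However, simulations of a lattice model by
M\"obius, Richter and Drittler~\cite{MRD92} gave an exponent close to $1.2$. M\"uller
and Wyart~\cite[Section III]{MW15} review the question whether many-particle stability
suppresses $g$ below the Efros--Shklovskii bound. The theoretical results in these
papers are heuristic or numerical. Theorem~\ref{thm:main} answers the question
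affirmatively for the model \eqref{ham} with $U$ large.

\medskip\noindent
{\bf 2.}
Hamiltonians of the form \eqref{ham} describe granular metals and arrays of
nanocrystals; see Zhang and Shklovskii~\cite[Section V]{ZS04} and Chen, Skinner and
Shklovskii~\cite{CSS12}. Without $G$, the energies $E_x$ are uniform on $[0,U]$. Large
$U$ thus means strong disorder, which is the regime for which \eqref{ESlaw} was
derived. Lemma~\ref{lem:adm} below shows that the stability conditions then reduce to
those of the two-state lattice model, in which $n_x\in\{0,1\}$. Our proof uses
\eqref{unif}, and does not cover the two-state model with i.i.d.\ site energies. Nor
does it cover small $U$.

\medskip\noindent
{\bf 3.}
The value of $\gamma$ that comes out of the proof is very small, and so the theorem is
compatible with an approximately linear gap over a wide range of energies. We prove no
lower bound on $g$, and leave open whether $g$ vanishes faster than every power.

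\medskip\noindent
{\bf 4.}
Several devices in the proof are borrowed. Lemma~\ref{lem:cells} is an analogue for
classical charges of the eigenvalue estimate of Minami~\cite{M96}, and its proof is a
discrete form of Alexandrov's estimate for the gradient image of a convex function.
Part (b) of Lemma~\ref{lem:resp} uses the argument behind the isolation lemma of
Mulmuley, Vazirani and Vazirani~\cite{MVV87}. The comparison of volumes in
Section~\ref{prop3} is in the spirit of the pattern theorem of Kesten~\cite{K63}.
The smearing of charges in Appendix~\ref{app} goes back to Onsager~\cite{O39}.


\section{Proof of Theorem~\ref{thm:main}}
\label{proof}

Section~\ref{prep} shows that only excitations of a special form need to be tested.
Section~\ref{3prop} states the three propositions and deduces the theorem.
Section~\ref{resp} bounds the response of the ground state to an external potential.
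From now on
\begin{equation}
U\geq192, \qquad b=\tfrac12U-48\geq\tfrac14U .
\end{equation}
Constants never depend on $\ell$.


\subsection{Preparation: admissible excitations}
\label{prep}

Given $u\in\R^\Lambda$, we call $q$ \emph{$u$-admissible} when
$q\in\{-1,0,1\}^\Lambda$ and $-q_xu_x\geq b$ for all $x$ with $q_x\neq0$.

\begin{lemma}
\label{lem:adm}
A vector $u\in\R^\Lambda$ lies in $K$ if and only if $\omega_u(q)\geq0$ for all
$u$-admissible $q$.
\end{lemma}

\begin{proof}
Suppose that $u\notin K$. Choose $\lambda\in(0,1)$ such that $v=\lambda u\in\partial K$.
Since $\omega_w(q)\to\infty$ as $|q|\to\infty$, locally uniformly in $w$, there is a
$q\in\Z^\Lambda\setminus\{0\}$ with $\omega_v(q)=0$. By \eqref{add},
$\omega_{v+Vq}(q')=\omega_v(q+q')\geq0$ for all $q'$, so that $v+Vq\in K$. Both $v$ and
$v+Vq$ are thus bounded by $U/2$, and
\begin{equation}
\label{tight}
|Uq_x+(Gq)_x|\leq U, \qquad x\in\Lambda .
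\end{equation}
Since $q$ is integer-valued, this gives $q_x(Gq)_x\leq0$ for all $x$. By
Lemma~\ref{lem:max}, $\|Gq\|_\infty\leq48\|q\|_\infty$. Inserting this into
\eqref{tight}, we get $\|q\|_\infty\leq U/(U-48)<2$, and hence $\|q\|_\infty=1$. If
$q_x\neq0$, then $q_x(v+Vq)_x\leq U/2$ yields
\[
-q_xv_x\geq\tfrac12U+q_x(Gq)_x\geq b .
\]
So $q$ is $u$-admissible, and $\omega_u(q)=(1-\lambda)\ip uq<0$. The converse is
trivial.
\end{proof}

\begin{corollary}
\label{cor:fibre}
Let $A\subset\Lambda$. Conditionally on $(u_x)_{x\notin A}$, the vector $(u_x)_{x\in A}$
is uniform on a convex set that contains $(-b,b)^A$ and is contained in
$[-U/2,U/2]^A$.
\end{corollary}

\begin{proof}
Take $u\in K$ and replace its coordinates in $A$ by numbers in $(-b,b)$. An excitation
that is admissible for the new vector vanishes on $A$, and so its cost has not changed.
Now apply Lemma~\ref{lem:adm} and \eqref{unif}.
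\end{proof}


\subsection{Three propositions}
\label{3prop}

A \emph{dipole} is an excitation $d=e_z-e_y$ with $y,z\in\Lambda$ and $|z-y|=1$. Its
cost is
\begin{equation}
\label{dipcost}
\omega_u(d)=(\tfrac12U+u_z)+(\tfrac12U-u_y)-1 .
\end{equation}
For $\eps\in(0,1)$, a site $x$ is called \emph{$\eps$-dressed} when there are dipoles
$d_1,\dots,d_j$, with $0\leq j\leq\log(1/\eps)$, such that
\begin{equation}
\omega_u(e_x+d_1+\dots+d_j)\leq\eps .
\end{equation}

The first proposition is an Efros--Shklovskii bound for dressed sites.

\begin{proposition}
\label{prop:dressed}
For every $\eta>0$ there is a $C=C(U,\eta)$ such that
\begin{equation}
\limsup_{\ell\to\infty}\frac1{\ell^2}\sum_{x\in\Lambda}
\Pr(x\text{ is $\eps$-dressed})\leq C\eps^{2-\eta},\qquad 0<\eps<1 .
\end{equation}
\end{proposition}

The second says that cheap dipoles are as hard to avoid as the points of a Poisson
process. It enters only through the proof of the third.

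\begin{proposition}
\label{prop:dipoles}
There is a $U_0$ such that the following holds for $U\geq U_0$. If $\cD$ is a set of
dipoles with disjoint supports and $\delta_d>0$ for $d\in\cD$, then
\begin{equation}
\Pr\big(\omega_u(d)>\delta_d\text{ for all }d\in\cD\big)
\leq\exp\Big[-\frac1{4U^2}\sum_{d\in\cD}\delta_d\Big].
\end{equation}
\end{proposition}

The third compares bare and dressed excitations.

\begin{proposition}
\label{prop:compare}
For $U\geq U_0$ there are $\gamma_0\in(0,1)$ and $\eps_0>0$ such that, for
$0<\eps<\eps_0$ and every site $o$ at distance at least $1/\eps$ from
$\Z^2\setminus\Lambda$,
\begin{equation}
\Pr(E_o\leq\eps)\leq\eps^3+\eps^{\gamma_0}\,\Pr(o\text{ is $3\eps$-dressed}).
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main} subject to
Propositions~\ref{prop:dressed}--\ref{prop:compare}]
Fix $\eps<\min(\eps_0,\frac13)$. The sites not covered by
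Proposition~\ref{prop:compare} form a vanishing fraction of $\Lambda$ as
$\ell\to\infty$. Average over the other sites and use Proposition~\ref{prop:dressed}
with $\eta=\gamma_0/2$. This gives
\[
\nu(\eps)\leq\eps^3+C\eps^{2+\gamma_0/2}.
\]
Since $\nu\leq1$, the first claim follows with $\gamma=\gamma_0/2$. By monotonicity,
$|E|\,g_x(|E|)\leq\Pr(E_x\leq2|E|)$ for $0<|E|\leq1$. Hence
$g(E)\leq\nu(2|E|)/|E|$, which gives the second claim.
\end{proof}


\subsection{Response to an external potential}
\label{resp}

For deterministic $f\in\R^\Lambda$, put
\begin{equation}
\|f\|_*=\ip f{V^{-1}f}^{1/2},\qquad
\Delta(f)=\max_{q\in\Z^\Lambda}\big\{-\omega_u(q)-\ip fq\big\}\geq0 .
\end{equation}
Thus $\Delta(f)$ is the energy gained by relaxation after $f$ is switched on, and
$\Delta(f)=0$ if and only if $u+f\in K$.

\begin{lemma}
\label{lem:resp}
{\rm (a)} $\E[\Delta(f)]=\frac12\|f\|_*^2$.\\
{\rm (b)} If $f$ is supported on at most $N$ sites, then
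$\Pr(\Delta(f)>0)\leq3\sqrt{N/b}\,\|f\|_*$.\\
{\rm (c)} $\Pr(\Delta(f+f')>0)\leq\Pr(\Delta(f)>0)+\Pr(\Delta(f')>0)$.
\end{lemma}

\begin{proof}
(a) Completing the square, we find
\[
\min_nH_{Q-V^{-1}f}(n)=\min_nH_Q(n)+\ip f{V^{-1}u}+\tfrac12\|f\|_*^2-\Delta(f).
\]
The two minima have the same law, because $Q$ is uniform modulo $\Z^\Lambda$. Moreover,
$\E[u]=0$ by the symmetry of $K$.

(b) Let $\tau>0$, and suppose that $\Delta(f)>0$ and $\Delta(2f)\leq\tau$. Choose $q$
with $\omega_u(q)+\ip fq<0$. Then
\[
\omega_u(q)<-\omega_u(q)-2\ip fq\leq\tau,
\]
and $q_x\neq0$ for some $x$ in the support of $f$. For this $x$, one of the vectors
$u\pm\tau e_x$ lies outside $K$. By Corollary~\ref{cor:fibre}, the latter event has
probability at most $\tau/b$ for each given $x$. Together with (a) and the Markov
inequality, this gives $\Pr(\Delta(f)>0)\leq2\|f\|_*^2/\tau+N\tau/b$. Optimise over
$\tau$.

(c) The set $K\setminus(K-f-f')$ is covered by $K\setminus(K-f)$ and
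$(K-f)\setminus(K-f-f')$. The last set is a translate of $K\setminus(K-f')$.
\end{proof}


\section{Proof of Propositions~\ref{prop:dressed}--\ref{prop:compare}}
\label{props}


\subsection{Proof of Proposition~\ref{prop:dressed}}
\label{prop1}

Fix an integer $m\geq4$ with $6/m\leq\eta$, and put $k=4m$. In this subsection
constants may depend on $U$ and $m$, and we may assume that $\eps$ is small. A square
is called \emph{marked} when it contains an $\eps$-dressed site.

\begin{lemma}
\label{lem:cells}
Let $B_1,\dots,B_k\subset\Lambda$ be squares of $\rho\times\rho$ sites, with
$\rho\geq\eps^{-1/m}$, at mutual distances at least $10k\rho$. Then
\begin{equation}
\Pr(B_1,\dots,B_k\text{ are all marked})\leq C(\eps\rho)^k .
\end{equation}
\end{lemma}

\begin{proof}
Put $h_a=\rho^{-1}1_{B_a}$, and $Q^t=Q+\sum_{a=1}^kt_ah_a$ for $t\in[0,1]^k$. Each
$Q^t$ is uniform modulo $\Z^\Lambda$. It therefore suffices to fix $Q$ and to show that
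the set $\mathcal T$ of those $t$ for which all the squares are marked in the
environment $Q^t$ has Lebesgue measure at most $C(\eps\rho)^k$.

\medskip\noindent
{\bf Step 1.}
Define $Y(n)\in\R^k$ by $Y_a(n)=\ip{h_a}{V(n-Q)}$. Up to a term that does not depend on
$n$, we have $H_{Q^t}(n)=H_Q(n)-t\cdot Y(n)$. Suppose that $n$ minimises $H_{Q^t}$ up
to an error $\eps$, and that $n'$ minimises $H_{Q^{t'}}$ up to an error $\eps$. Adding
the two resulting inequalities, we obtain
\begin{equation}
\label{mono}
(t-t')\cdot\big(Y(n)-Y(n')\big)\geq-2\eps .
\end{equation}

\medskip\noindent
{\bf Step 2.}
Let $t\in\mathcal T$, and let $n^t$ be the ground state for $Q^t$. For each $c$, let
$p_c$ be an excitation that shows that some site $x_c\in B_c$ is dressed. Let
$\Sigma_t$ be the convex hull of $Y(n^t)$ and $Y(n^t+p_1),\dots,Y(n^t+p_k)$. Its edges
at $Y(n^t)$ are the columns of the matrix $A_{ac}=\ip{Vh_a}{p_c}$.

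We have $0\leq Vh_a\leq C$ everywhere, $Vh_a\geq1/\sqrt2$ on $B_a$, and
$Vh_a\leq1/(10k)$ on the other squares. A dipole $d=e_z-e_y$ satisfies
$|(Vd)_x|\leq C(1+|x-y|)^{-2}$, and so $|\ip{Vh_a}d|\leq C\rho^{-1}\log\rho$. For small
$\eps$, the dipoles in $p_c$ therefore contribute at most $1/(10k)$ to $A_{ac}$ in
absolute value. Thus $A$ is the sum of a diagonal matrix with entries at least
$1/\sqrt2$ and a matrix with operator norm at most $\frac15$. Hence
$|Aw|\geq\frac12|w|$ for all $w\in\R^k$. Since $\Sigma_t$ contains a translate of
$k^{-1}A[0,1]^k$, it contains a ball of radius $1/(4k)$.

Furthermore, $\|h_a\|_1=\rho$ and $\|V(n^t-Q^t)\|_\infty\leq U/2$, so that
\[
|Y_a(n^t)|\leq|\ip{h_a}{V(n^t-Q^t)}|+\sum_c\ip{h_a}{Vh_c}\leq C\rho .
\]
The entries of $A$ are bounded, and so $\Sigma_t\subset[-C\rho,C\rho]^k$.

\medskip\noindent
{\bf Step 3.}
Fix a grid in $\R^k$ whose mesh is small in terms of $k$. By Step 2, each $\Sigma_t$
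contains a ball of radius $1/(8k)$ centred at one of at most $C\rho^k$ grid points.
Suppose that $t\neq t'$ share such a ball. By linearity, \eqref{mono} gives
$(t-t')\cdot(w-w')\geq-2\eps$ for all $w\in\Sigma_t$ and $w'\in\Sigma_{t'}$. Choosing
antipodal points of the ball with $w'-w$ in the direction of $t-t'$, we get
$|t-t'|\leq8k\eps$. So $\mathcal T$ is covered by $C\rho^k$ sets of diameter at most
$8k\eps$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dressed}]
Put $\beta=\lceil\eps^{-1/m}\rceil$. Let $B\subset\Lambda$ be a square of side
$\beta^{m-2}$, and partition it successively into squares of side $\beta^j$,
$j=m-3,\dots,1$. There is a number $k'=k'(k)$ such that any $k'$ distinct squares of
side $\beta^j$ in the partition include $k$ squares at mutual distances at least
$10k\beta^j$. By Lemma~\ref{lem:cells}, the probability that a given square of side
$\beta^{j+1}$ contains $k'$ marked squares of side $\beta^j$ is at most
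\[
C\beta^{2k}(\eps\beta^j)^k\leq C(\eps\beta^{m-1})^k\leq C\eps^{k/m}=C\eps^4 .
\]
The partitions consist of at most $C\eps^{-2}$ squares in total. Hence, outside an
event of probability $C\eps^2$, the square $B$ contains at most $(k')^m\beta^2$ dressed
sites. Since $|B|\leq C\eps^{-2}$, the expected number of dressed sites in $B$ is at
most $C\beta^2$. Their expected fraction is thus at most
\[
C\beta^{6-2m}\leq C\eps^{2-6/m}.
\]
Disjoint translates of $B$ cover all but $o(\ell^2)$ sites of $\Lambda$.
\end{proof}


\subsection{Proof of Proposition~\ref{prop:dipoles}}
\label{prop2}

\begin{proof}
There are three steps. In this proof $C$ denotes absolute constants.

\medskip\noindent
{\bf Step 1.}
Fix a dipole $d=e_z-e_y$. For $x\in\Z^2\setminus\{y,z\}$ put
\[
f_+(x)=|x-z|^{-1},\qquad f_-(x)=-|x-y|^{-1},\qquad f_0(x)=f_+(x)+f_-(x),
\]
and let these functions vanish at $y$ and $z$. We use the same symbols for their
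restrictions to $\Lambda$. We claim that, for $U$ large enough,
\begin{equation}
\label{quiet}
\Pr\big(\Delta(f_0)=0,\ \Delta(f_+)\leq\tfrac14,\ \Delta(f_-)\leq\tfrac14\big)
\geq\tfrac12 .
\end{equation}

Let $(\chi_j)_{j\geq0}$ be a partition of unity in the plane such that $\chi_j$ has
Lipschitz constant $C2^{-j}$, vanishes for $|x-y|>2^{j+1}$ and, if $j\geq1$, vanishes
for $|x-y|<2^{j-1}$. The increments of $f_\pm\chi_j$ between neighbouring sites are at
most $C4^{-j}$, and those of $f_0\chi_j$ are at most $C8^{-j}$. By
Lemma~\ref{lem:cap},
\[
\|f_\pm\chi_j\|_*\leq C\min(2^{-j/2},U^{-1/2}),\qquad
\|f_0\chi_j\|_*\leq C2^{-3j/2}.
\]
Summing the first bound, we get $\|f_\pm\|_*\leq CU^{-1/2}\log U$. By
Lemma~\ref{lem:resp}(a), it follows that
$\Pr(\Delta(f_\pm)>\frac14)\leq CU^{-1}(\log U)^2$. Since $f_0\chi_j$ is supported on
at most $C4^j$ sites, Lemma~\ref{lem:resp}(b,c) gives
\[
\Pr(\Delta(f_0)>0)\leq Cb^{-1/2}\sum_{j\geq0}2^{j}\,2^{-3j/2}\leq CU^{-1/2}.
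\]
This proves \eqref{quiet} for $U\geq U_0$, with $U_0$ an absolute constant.

\medskip\noindent
{\bf Step 2.}
Let $\mathcal G$ be the event that, for all $q'\in\Z^\Lambda$ vanishing on $\{y,z\}$,
\[
\omega_u(q')+\ip{f_0}{q'}\geq0,\qquad \omega_u(q')+\ip{f_\pm}{q'}\geq-\tfrac14 .
\]
It depends only on the coordinates of $u$ outside $\{y,z\}$, and
$\Pr(\mathcal G)\geq\frac12$ by \eqref{quiet}. Take $u\in K$ satisfying $\mathcal G$,
and let $0<t\leq\frac14$. Replace $u_z$ and $u_y$ by any values for which
$\alpha_+=\frac12U+u_z$ and $\alpha_-=\frac12U-u_y$ satisfy
\begin{equation}
\label{strip}
\tfrac14\leq\alpha_+\leq\tfrac34,\qquad 0\leq\alpha_++\alpha_--1\leq t .
\end{equation}
An admissible excitation for the new vector has one of the forms $q'$, $e_z+q'$,
$-e_y+q'$ or $d+q'$, with $q'$ as above. Its cost is one of the numbers
\[
\omega_u(q'),\qquad
\alpha_\pm+\omega_u(q')+\ip{f_\pm}{q'},\qquad
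\alpha_++\alpha_--1+\omega_u(q')+\ip{f_0}{q'} ,
\]
all of which are non-negative. By Lemma~\ref{lem:adm}, the new vector lies in $K$. The
region \eqref{strip} has area $t/2$, and so Corollary~\ref{cor:fibre} and
\eqref{dipcost} yield
\begin{equation}
\label{dipdens}
\Pr(\omega_u(d)\leq t)\geq\frac t{4U^2},\qquad 0<t\leq\tfrac14 .
\end{equation}

\medskip\noindent
{\bf Step 3.}
Put $\varphi(t)=\Pr(\omega_u(d)>t\delta_d\text{ for all }d\in\cD)$ for $t\geq0$. The
constraints are affine in $(u,t)$. Hence $\varphi$ is log-concave by Pr\'ekopa's
theorem. Since $\varphi(0)=1$, we have $\varphi(1)\leq\varphi(t)^{1/t}$ for $0<t<1$. By
Corollary~\ref{cor:fibre}, two given constraints fail simultaneously with probability
$O(t^2)$. The Bonferroni inequality and \eqref{dipdens} therefore give
\[
\varphi(t)\leq1-\frac t{4U^2}\sum_{d\in\cD}\delta_d+O(t^2),\qquad t\downarrow0 .
\]
Raise this to the power $1/t$ and let $t\downarrow0$.
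\end{proof}


\subsection{Proof of Proposition~\ref{prop:compare}}
\label{prop3}

\begin{proof}
We start from a potential with $E_o\leq\eps$ and lower the cost of some cheap dipoles,
until they flip when an electron is added at $o$. The dipoles are chosen in opposite
pairs, whose joint potential is summable. An excitation that contains only one member
of a pair will be compared with an excitation of the original potential in which that
member is replaced by a parallel and much cheaper dipole further out.

There are five steps. We use coordinates with $o$ as the origin, and take $\eps$ small
in terms of $U$. Again $C$ denotes absolute constants. We may assume that
$\Pr(E_o\leq\eps)\geq\eps^3$.

\medskip\noindent
{\bf Step 1: Scales.}
Choose $\kappa=\kappa(U)\geq1$ so large that $L=\lceil\sqrt{200\kappa}\,\rceil$
satisfies
\begin{equation}
\label{kappa}
\frac{\kappa}{8U^2}-4\log2\geq200\log L ,
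\end{equation}
and that $\kappa$ exceeds the absolute constant in \eqref{quad} below. Put
\[
M=\Big\lfloor\frac{\log(1/\eps)}{40\log L}\Big\rfloor,\qquad
r_i=L^{2i}\lceil\eps^{-2/5}\rceil,\quad 1\leq i\leq M .
\]
Then $\eps^{-2/5}\leq r_i\leq2\eps^{-9/20}$. For $r\in\N$, consider the two
\emph{families}
\[
\cD^\pm(r)=\big\{e_{\pm(2j+1,j')}-e_{\pm(2j,j')}\colon\,r\leq j<2r,\ 0\leq j'<r\big\},
\]
each of which consists of $r^2$ dipoles that move an electron away from the origin. For
$d=e_z-e_y\in\cD^\pm(r)$, the mean value theorem gives
\begin{equation}
\label{ad}
a_d:=-\ip{e_o}{Vd}=\frac1{|y|}-\frac1{|z|}\in\Big[\frac1{24r^2},\frac1{4r^2}\Big].
\end{equation}
Such a dipole is called \emph{cheap} when $\omega_u(d)\leq\kappa r^{-2}$.

\emph{Block} $i$ consists of the two \emph{inner} families $\cD^\pm(r_i)$ and the two
\emph{outer} families $\cD^\pm(Lr_i)$. The dipoles in these $4M$ families lie in
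$\Lambda$ and have disjoint supports. Dipoles $d,d'$ from different families are at
distance at least $\eps^{-2/5}$, so that $|\ip d{Vd'}|\leq C\eps^{6/5}$. Consequently,
if a set $F$ contains at most one dipole from each family, then
\begin{equation}
\label{Gamma}
\Gamma(F):=\sum_{\{d,d'\}\subset F,\ d\neq d'}\ip d{Vd'}
\quad\text{satisfies}\quad |\Gamma(F)|\leq CM^2\eps^{6/5}\leq\tfrac12\eps .
\end{equation}

Put $R_i=10Lr_i$ and
\begin{equation}
\label{psi}
\psi_i(x)=2\kappa r_i^{-2}\min\big\{1,(R_i/|x|)^3\big\},
\qquad\text{so that}\quad\sum_{x\in\Z^2}\psi_i(x)\leq C\kappa L^2 .
\end{equation}
Suppose that $p$ is one of the following:
\begin{itemize}
\item $d^++d^-$, with $d^+\in\cD^+(r_i)$ and $d^-\in\cD^-(r_i)$;
\item $d-d'$, with $d\in\cD^\pm(r_i)$ and $d'\in\cD^\pm(Lr_i)$ for the same sign.
\end{itemize}
Then $p$ is the difference of a dipole and one of its translates, and is supported in
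$\{|x|\leq R_i/2\}$. The second derivatives of $|x|^{-1}$ are $O(|x|^{-3})$, and so
\begin{equation}
\label{quad}
|(Vp)_x|\leq CR_i|x|^{-3}\leq\psi_i(x),\qquad |x|>R_i .
\end{equation}

\medskip\noindent
{\bf Step 2: A typical event.}
Call a block \emph{usable} when each of its four families contains a cheap dipole. If
fewer than $M/2$ blocks are usable, then at least $M/2$ families contain no cheap
dipole. By Proposition~\ref{prop:dipoles} and \eqref{kappa}, this has probability at
most
\begin{equation}
\label{unusable}
2^{4M}\exp\big[-\kappa M/(8U^2)\big]\leq L^{-200M}\leq\eps^4 .
\end{equation}

Put $\delta=2\kappa\sum_{i=1}^Mr_i^{-2}\leq C\kappa\eps^{4/5}$. Call an inner dipole
$d=e_z-e_y$ \emph{fragile} when it is cheap and there is a $q\in\Z^\Lambda$ with
\[
(q_z,q_y)\in\{(1,0),(0,-1)\},\qquad\omega_u(q)\leq\delta .
\]
Let $d$ belong to block $i$, and condition on all coordinates of $u$ outside $\{y,z\}$.
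These include $u_o$. The minimum of $\omega_u(q)$ over all $q$ with $(q_z,q_y)=(1,0)$
equals $u_z$ plus a constant, and is non-negative. So it is at most $\delta$ only if
$u_z$ lies in a certain interval of length $\delta$. The same holds for the other
pattern, with $u_y$ in place of $u_z$. Cheapness confines $u_z-u_y$ to an interval of
length $\kappa r_i^{-2}$. By Corollary~\ref{cor:fibre}, the conditional probability
that $d$ is fragile is at most $2\delta\kappa r_i^{-2}/(2b)^2$. Summing over $d$, we
obtain
\begin{equation}
\label{fragile}
\Pr(\text{some inner dipole is fragile}\mid E_o\leq\eps)
\leq\kappa M\delta/b^2\leq\tfrac14 .
\end{equation}

Let $\cE$ be the set of $u\in K$ such that $E_o\leq\eps$, at least $M/2$ blocks are
usable, and no inner dipole is fragile. By \eqref{unusable} and \eqref{fragile},
\begin{equation}
\label{typical}
\Pr(\cE)\geq\tfrac34\Pr(E_o\leq\eps)-\eps^4\geq\tfrac12\Pr(E_o\leq\eps).
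\end{equation}

\medskip\noindent
{\bf Step 3: The dressing maps.}
A \emph{cloud} is a set $D=\bigcup_{i\in S}D_i$, where $S\subset\{1,\dots,M\}$ and
$D_i$ consists of one dipole from $\cD^+(r_i)$ and one from $\cD^-(r_i)$. Let $\cE_D$
be the set of $u\in\cE$ for which all blocks in $S$ are usable and all dipoles in $D$
are cheap. The site $o$ and the sites of the dipoles in $D$ are called \emph{special}.
Put $\theta=1/(96\kappa)$ and $\psi=\sum_{i\in S}\psi_i$, and note that
$\psi\leq\delta\leq b/2$. Define an affine map $T_D\colon u\mapsto u'$ as follows.
\begin{itemize}
\item[(i)] If $x$ is not special, then $u'_x=(1-\psi(x)/b)\,u_x$.
\item[(ii)] If $d=e_z-e_y\in D$, then $u'_y=u_y$, and $u'_z$ is determined by
\begin{equation}
\label{newd}
\omega_{u'}(d)=\tfrac14a_d+\theta\,\omega_u(d).
\end{equation}
\item[(iii)] The coordinate $u'_o$ is determined by
\begin{equation}
\label{newo}
\omega_{u'}(e_o)=\omega_u(e_o)+\eps+\sum_{d\in D}\big(a_d-\omega_{u'}(d)\big).
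\end{equation}
\end{itemize}
The linear part of $T_D$ is triangular. By \eqref{psi},
\begin{equation}
\label{jac}
\det T_D=\theta^{2|S|}\prod_{x\text{ not special}}\big(1-\psi(x)/b\big)\geq\zeta^{|S|},
\qquad\zeta=\theta^2e^{-C\kappa L^2}.
\end{equation}
The number $\zeta>0$ depends on $U$ only. For $u\in\cE_D$ and $d\in D_i$, it follows
from \eqref{ad} and \eqref{newd} that
\begin{equation}
\label{window}
\tfrac14a_d\leq\omega_{u'}(d)\leq\tfrac12a_d,\qquad
|\omega_{u'}(d)-\omega_u(d)|\leq\kappa r_i^{-2}.
\end{equation}
In particular, $0\leq u'_o-u_o\leq\eps+\delta$.

\medskip\noindent
{\bf Step 4: $T_D$ maps $\cE_D$ into $K$.}
Let $u\in\cE_D$ and $u'=T_Du$, and let $q$ be $u'$-admissible. By Lemma~\ref{lem:adm},
it suffices to show that $\omega_{u'}(q)\geq0$.

We have $u_o\leq-\frac12U+\eps$. For $d=e_z-e_y\in D$, \eqref{dipcost} gives
$u_z\leq-\frac12U+2$ and $u_y\geq\frac12U-2$. The map $T_D$ moves these coordinates by
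less than $1$. Hence admissibility forces
\[
\sigma:=q_o\in\{0,1\},\qquad q_z\in\{0,1\},\qquad q_y\in\{0,-1\}.
\]
Let $q'$ be the restriction of $q$ to the non-special sites, and put
$\Psi_i=\sum_x\psi_i(x)|q'_x|$. If $q'_x\neq0$, then $-q_xu_x\geq-q_xu'_x\geq b$, and
so $q_x(u'_x-u_x)\geq\psi(x)$. Therefore
\begin{equation}
\label{stab}
\omega_{u'}(q')\geq\omega_u(q')+\sum_{i\in S}\Psi_i .
\end{equation}

Suppose first that $q$ is non-zero at exactly one of the two sites of some $d\in D$.
Since $d$ is not fragile, we have $\omega_u(q)>\delta$. By \eqref{window}, \eqref{stab}
and $u'_o\geq u_o$, it follows that $\omega_{u'}(q)\geq\omega_u(q)-\delta>0$.

In the remaining case,
\[
q=\sigma e_o+\sum_{d\in F}d+q'\qquad\text{for some }F\subset D .
\]
Put $F_i=F\cap D_i$. For $i\in S$ we define a set of dipoles $\tilde F_i$ as follows.
\begin{itemize}
\item[(a)] If $q'_x\neq0$ for some $|x|\leq R_i$, then $\tilde F_i=F_i$.
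\item[(b)] If (a) does not apply and $|F_i|\in\{0,2\}$, then $\tilde F_i=\emptyset$.
\item[(c)] If (a) does not apply and $F_i=\{d\}$ with $d\in\cD^\pm(r_i)$, then
$\tilde F_i$ consists of one cheap dipole from the family $\cD^\pm(Lr_i)$ with the same
sign. It exists because block $i$ is usable.
\end{itemize}
Put $\tilde F=\bigcup_{i\in S}\tilde F_i$, and
\[
\tilde q=\sigma e_o+\sum_{d\in\tilde F}d+q',\qquad
p_i=\sum_{d\in F_i}d-\sum_{d\in\tilde F_i}d .
\]
By \eqref{add},
\begin{equation}
\label{expand}
\begin{aligned}
\omega_{u'}(q)={}&\omega_{u'}(q')+\sigma\big[\omega_{u'}(e_o)+\ip{e_o}{Vq'}\big]\\
&+\sum_{d\in F}\big[\omega_{u'}(d)-\sigma a_d+\ip d{Vq'}\big]+\Gamma(F),
\end{aligned}
\end{equation}
and the same identity holds with $(u,\tilde q,\tilde F)$ in place of $(u',q,F)$.
Subtract the two identities. Using $\omega_u(\tilde q)\geq0$, \eqref{newo} and
\eqref{stab}, and dropping the term $\sigma\sum_{d\in\tilde F}a_d\geq0$, we arrive at
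\begin{equation}
\label{key}
\omega_{u'}(q)\geq\sigma\eps+\Gamma(F)-\Gamma(\tilde F)
+\sum_{i\in S}\Big[s_i+\Psi_i+\ip{Vp_i}{q'}-\sum_{d\in\tilde F_i}\omega_u(d)\Big],
\end{equation}
where
\[
s_i=\begin{cases}
\sum_{d\in F_i}\omega_{u'}(d),&\sigma=0,\\[0.5ex]
\sum_{d\in D_i\setminus F_i}\big(a_d-\omega_{u'}(d)\big),&\sigma=1 .
\end{cases}
\]
By \eqref{ad} and \eqref{window}, each summand in $s_i$ is at least $1/(96r_i^2)$.

The $i$-th bracket in \eqref{key} is at least $s_i/2$. Indeed:
\begin{itemize}
\item In case (a), $p_i=0$ and
$\Psi_i\geq2\kappa r_i^{-2}\geq\sum_{d\in\tilde F_i}\omega_u(d)$.
\item In case (b), $\Psi_i+\ip{Vp_i}{q'}\geq0$ by \eqref{quad}, and $\tilde F_i$ is
empty.
\item In case (c), again $\Psi_i+\ip{Vp_i}{q'}\geq0$ by \eqref{quad}. For either value
of $\sigma$, the sum $s_i$ has exactly one summand. The dipole in $\tilde F_i$ costs at
most $\kappa(Lr_i)^{-2}\leq1/(200r_i^2)\leq s_i/2$.
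\end{itemize}
By \eqref{Gamma}, $|\Gamma(F)-\Gamma(\tilde F)|\leq\eps$. If $\sigma=1$, then this
error is absorbed by the term $\sigma\eps$. If $\sigma=0$ and $F\neq\emptyset$, then
some $s_i$ is at least $\eps^{9/10}/384\geq2\eps$, which absorbs the error as well. If
$F=\emptyset$, then $\tilde F=\emptyset$ and there is no error. In all cases
$\omega_{u'}(q)\geq0$.

\medskip\noindent
{\bf Step 5: Counting.}
Let $u'=T_Du$ with $u\in\cE_D$. By \eqref{expand} with $\sigma=1$, $F=D$ and $q'=0$,
together with \eqref{newo} and \eqref{Gamma},
\[
\omega_{u'}\Big(e_o+\sum_{d\in D}d\Big)=\omega_u(e_o)+\eps+\Gamma(D)\leq3\eps .
\]
Since $|D|\leq2M\leq\log(1/(3\eps))$, the site $o$ is $3\eps$-dressed for $u'$.

Next we show that the cloud can be read off from $u'$, namely,
\begin{equation}
\label{recover}
D=\big\{d\text{ inner}\colon\,\omega_{u'}(d)\leq\tfrac12a_d\big\}.
\end{equation}
The inclusion $\subset$ is part of \eqref{window}. Suppose that an inner dipole
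$d=e_z-e_y\notin D$ satisfies $\omega_{u'}(d)\leq\frac12a_d$. Since $u'\in K$,
\eqref{dipcost} gives $u'_z<0<u'_y$. Neither site is special, and so (i) implies that
$\omega_u(d)\leq\omega_{u'}(d)$. But then
\[
\omega_u(e_o+d)=\omega_u(e_o)+\omega_u(d)-a_d\leq\eps-\tfrac12a_d<0,
\]
which contradicts $u\in K$. This proves \eqref{recover}.

The sets $T_D(\cE_D)$ are therefore disjoint subsets of $K$, on each of which $o$ is
$3\eps$-dressed. If $u\in\cE$, then every set $S$ of usable blocks carries at least one
cloud $D$ with $u\in\cE_D$. By \eqref{unif} and \eqref{jac},
\[
\Pr(o\text{ is $3\eps$-dressed})\geq\sum_D\zeta^{|D|/2}\,\Pr(\cE_D)
\geq(1+\zeta)^{M/2}\,\Pr(\cE).
\]
Combine this with \eqref{typical} and the definition of $M$. The claim follows for any
positive $\gamma_0<\log(1+\zeta)/(80\log L)$.
\end{proof}


\appendix

\section{Basic facts about the Coulomb kernel}
\label{app}

We regard $\Z^2$ as a subset of a plane in $\R^3$. By Newton's theorem, a unit charge
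spread uniformly over the sphere with centre $x$ and radius $a$ has potential
$\min(a^{-1},|w-x|^{-1})$ at $w\in\R^3$.

\begin{lemma}
\label{lem:pos}
The matrix $G+2\,\mathrm{Id}$ is positive semi-definite. Hence
$V\geq(U-2)\,\mathrm{Id}$.
\end{lemma}

\begin{proof}
For $q\in\R^\Lambda$, let $\mu_q$ be the signed measure that spreads the charge $q_x$
over the sphere of radius $\frac12$ around $x$, and let $\Phi_q$ be its potential. The
spheres have disjoint interiors, and so
\begin{equation}
\label{energy}
\ip q{(G+2\,\mathrm{Id})q}=\int\Phi_q\,d\mu_q
=\frac1{4\pi}\int_{\R^3}|\nabla\Phi_q|^2\geq0 .
\end{equation}
\end{proof}

\begin{lemma}
\label{lem:max}
If $q\in\R^\Lambda$ satisfies $q_x(Gq)_x\leq0$ for all $x$, then
$\|Gq\|_\infty\leq48\|q\|_\infty$.
\end{lemma}

\begin{proof}
We may assume that $\|q\|_\infty=1$. Put
\[
\Phi(w)=\sum_xq_x\min(12,|w-x|^{-1}),\qquad s=\sup_{\R^3}|\Phi|>0.
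\]
Replacing $q$ by $-q$ if necessary, we may assume that $s=\sup\Phi$. The function
$\Phi$ is continuous, tends to zero at infinity, and is subharmonic off the spheres of
radius $\frac1{12}$ around the sites with $q_x>0$. By the maximum principle,
$\Phi(w)=s$ at a point $w$ of one such sphere, with centre $x$ say.

Let $\Phi^x$ be the sum defining $\Phi$ with the term of $x$ left out. It is harmonic
in the open ball of radius $\frac{11}{12}$ around $x$, is bounded by $s+12$, and
satisfies $\Phi^x(x)=(Gq)_x\leq0$. The gradient estimate for harmonic functions on
balls of radius $\frac12$ gives $|\nabla\Phi^x|\leq6(s+12)$ on the segment from $x$ to
$w$. Hence
\[
s\leq12+\Phi^x(w)\leq12+\tfrac12(s+12),
\]
and so $s\leq36$. Finally, $|(Gq)_y|=|\Phi(y)-12q_y|\leq48$ for all $y\in\Lambda$.
\end{proof}

\begin{lemma}
\label{lem:cap}
Let $U\geq4$. Suppose that $f\colon\Z^2\to\R$ vanishes outside a disc of radius
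$r\geq1$, and that its increments between neighbouring sites are at most $A/r$. Then
its restriction to $\Lambda$ satisfies
\begin{equation}
\|f\|_*^2\leq CA^2\min(r,\,r^2/U)
\end{equation}
with an absolute constant $C$.
\end{lemma}

\begin{proof}
Since $|f|\leq CA$, the second bound follows from Lemma~\ref{lem:pos}. For the first,
take a Lipschitz extension of $f$ to $\R^3$ and multiply it by a cut-off. This gives an
extension $\bar f$ with Lipschitz constant $CA/r$ that vanishes outside a ball of
radius $2r$. In particular, $\int|\nabla\bar f|^2\leq CA^2r$. For $q\in\R^\Lambda$,
\eqref{energy} gives
\[
\Big|\int\bar f\,d\mu_q\Big|
=\frac1{4\pi}\Big|\int\nabla\bar f\cdot\nabla\Phi_q\Big|
\leq CA\sqrt r\,\ip q{Vq}^{1/2}.
\]
At most $Cr^2$ of the spheres meet the support of $\bar f$. Hence, by the
Cauchy--Schwarz inequality and Lemma~\ref{lem:pos},
\[
\Big|\ip fq-\int\bar f\,d\mu_q\Big|\leq CA\,\ip qq^{1/2}\leq CA\,\ip q{Vq}^{1/2}.
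\]
Thus $|\ip fq|\leq CA\sqrt r\,\ip q{Vq}^{1/2}$. Now take $q=V^{-1}f$.
\end{proof}


\end{document}
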